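\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\erf}{\operatorname{erf}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quadratic NLS in two and three dimensions]{Optimal well-posedness with angular regularity and small data blow-up for the quadratic nonlinear Schr\"odinger equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

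\begin{document}
\subjclass[2020]{35Q55, 35B30, 35B44}
\keywords{Schr\"odinger equation; well-posedness; angular regularity; blow-up; Strauss exponent}

\begin{abstract}
We study the Schr\"odinger equation with the nonlinearity $\eta|u|^2$ on $\R^d$, $d=2,3$, for data in $H^s$ with $\sigma\ge0$ angular derivatives. We prove that it is locally well-posed if and only if $s>-1/2$ and $\sigma\ge-2s-1/2$. This extends a theorem of Hirayama, Kinoshita, and Okamoto to $\R^3$ and settles the endpoint $s=-1/2$. In $\R^2$ we show that exactly half of their angular regularity is needed to solve the equation in $H^s$. In $\R^3$, where $s=-1/2$ is scaling critical, every nonzero solution with data in $L^1\cap L^2$ blows up in finite time, and the logarithm of the lifespan for Schwartz data of size $\eps$ is comparable to $\eps^{-2}$. The main tools are a weighted trace inequality and a self-similar test function with positive real part.
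\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu-\Delta u=\eta|u|^2,\quad (t,x)\in[0,T)\times\R^d,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
with $\eta\in\C\setminus\{0\}$. If $u$ is a solution, so is
\[
u_\lambda(t,x)=\lambda^2u(\lambda^2t,\lambda x),\qquad\lambda>0,
\]
and the critical Sobolev index is $s_c=d/2-2$. Our purpose is to determine how far angular regularity of the data lowers the Sobolev regularity needed to solve \eqref{NLS}. For $d=1$ there is no angular variable, and for $d\ge4$ the index $s_c$ is reached without further assumptions \cite{CW90}. We therefore take $d\in\{2,3\}$.

Let us review the local theory. Well-posedness in $H^s(\R^d)$ for $s>-1/4$ is due to Kenig, Ponce, and Vega \cite{KPV96} for $d=1$, to Colliander, Delort, Kenig, and Staffilani \cite{CDKS01} for $d=2$, and to Tao \cite{Tao01} for $d=3$. The endpoint $s=-1/4$ was reached by Kishimoto and Tsugawa \cite{KT10} for $d=1$ and by Kishimoto \cite{Ki08} for $d=2$. Norm inflation occurs for $s<-1/4$ and $d\le3$ \cite{IU15,Ki18}. Hirayama, Kinoshita, and Okamoto \cite{HKO} went below this threshold in the spaces $H^{s,\sigma}(\R^d)$ given by
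\[
\|f\|_{H^{s,\sigma}}=\|\la\Omega\ra^\sigma f\|_{H^s},\qquad
\la\Omega\ra=(1-\Delta_{\mathbb S^{d-1}})^{1/2}.
\]
For $d=2$ and $-1/2<s\le-1/4$, they proved local well-posedness if $\sigma\ge-2s-1/2$, and discontinuity of the flow otherwise. For $s\le-1/2$, they showed that the flow on radial data is not $C^2$, which does not exclude well-posedness.

In three dimensions, the endpoint $s=-1/2=s_c$ is tied by scaling to the global problem for small data. Here the power $2$ is the Strauss exponent \cite{St81}. For the nonlinearities $u^2$ and $\overline u^2$, small localized data give global solutions \cite{HN00,GMS09}, and Bejenaru, Borges, and Chan \cite{BBC} have extended this to small data in $\dot H^{-1/2}(\R^3)$. For $|u|^2$, Ginibre and Hayashi \cite{GH95} proved almost global existence. Global existence is known if the nonlinearity is weakened at low frequencies \cite{Wa16,Su23}. Small data blow-up is known for $|u|^p$ with $p\le1+2/d$ \cite{IW13}, and for $p<1+4/d$ with slowly decaying data \cite{II15}; see also \cite{MS25} on the nonexistence of scattering states. Whether small, smooth, localized data give global solutions of \eqref{NLS} in $\R^3$ is recorded as open in \cite[Section 1]{BBC}.

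Before stating the results we fix the notion of solution. Put $\cP=i\partial_t+\Delta$, and let $\la\cdot,\cdot\ra$ be the bilinear distributional pairing. A \emph{weak solution} on $[0,T)$ is a function $u\in L^2_{\rm loc}([0,T)\times\R^d)$ such that
\begin{equation}\label{weak}
\eta\iint|u|^2\Psi\,dxdt+\iint u\,\cP\Psi\,dxdt=-i\la u_0,\Psi(0)\ra
\end{equation}
for all $\Psi\in C_c^\infty([0,T)\times\R^d)$. Every $u_0\in L^2$ has a unique maximal solution in $C([0,T^*);L^2)\cap L^{8/d}_{\rm loc}([0,T^*);L^4)$; see \cite{Ts87} and \eqref{Str} below. We call it the \emph{$L^2$-solution} and write $T^*=T^*(u_0)$.

We say that \eqref{NLS} is \emph{locally well-posed from $H^{s,\sigma}$ to $H^{s,\rho}$} if the following holds. For every ball of $H^{s,\sigma}$ there are $T>0$ and a continuous map from the ball to $C([0,T];H^{s,\rho})$ that assigns to each datum a weak solution, and for Schwartz data this solution equals the $L^2$-solution while both exist. If $\rho=\sigma$, we say \emph{locally well-posed in $H^{s,\sigma}$}.

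\begin{thm}\label{thm1}
Let $d\in\{2,3\}$, $s\in\R$, and $\sigma\ge0$. Then \eqref{NLS} is locally well-posed in $H^{s,\sigma}(\R^d)$ if and only if
\[
s>-\tfrac12\quad\text{and}\quad\sigma\ge-2s-\tfrac12.
\]
In this case the data-to-solution map is Lipschitz, and the solution is unique in the space $Z^{s,\sigma}([0,T])$ of Definition \ref{defZ}.
\end{thm}

In two dimensions we obtain a stronger result.

\begin{thm}\label{thm2}
Let $d=2$, $s\in\R$, and $0\le\rho\le\sigma$. Then \eqref{NLS} is locally well-posed from $H^{s,\sigma}$ to $H^{s,\rho}$ if and only if
\[
s>-\tfrac12\quad\text{and}\quad2\sigma-\rho\ge-2s-\tfrac12.
\]
If these conditions hold and $s\le0$, then
\[
u-e^{-it\Delta}u_0\in Z^{0,\rho}([0,T])\subset C([0,T];H^{0,\rho}),
\]
and $u$ is the only weak solution with this property.
\end{thm}

\begin{rem}
The main theorem of \cite{HKO} is the sufficiency in Theorem \ref{thm2} for $\rho=\sigma$, without the smoothing statement. The case $\rho=0$ solves \eqref{NLS} in $C([0,T];H^s)$ as soon as $\sigma\ge\max(0,-s-1/4)$, which is half of the angular regularity assumed there. For $d=3$, Theorem \ref{thm1} covers the whole subcritical range. It includes well-posedness in $H^{-1/4}(\R^3)$, which we have not found in the literature.
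\end{rem}

The solutions are constructed by iteration. We use the modulation weight of \cite{HKO}, which goes back to \cite{BT06,KT10}. The new ingredient is a weighted trace inequality for functions of bounded angular frequency (Lemma \ref{trace}). Together with the Cauchy--Schwarz inequality, it replaces the planar geometric argument of \cite[Section 3]{HKO}, and it works in both dimensions.

The remaining theorems describe what happens outside these ranges.

\begin{thm}\label{thm3}
Let $0\le\rho\le\sigma$ and $0<t\le1/12$. Assume that
\[
\text{\rm(i)}\ \ d\in\{2,3\},\ \ 2\sigma-\rho<-2s-\tfrac12,
\qquad\text{or}\qquad
\text{\rm(ii)}\ \ d=2,\ \ s\le-\tfrac12.
\]
Then there are $f_n\in\cS(\R^d)$, radial in case {\rm(ii)}, such that $f_n\to0$ in $H^{s,\sigma}$, $T^*(f_n)>1$, and the $L^2$-solutions satisfy $\inf_n\|u_n(t)\|_{H^{s,\rho}}>0$.
\end{thm}

At the critical endpoint in $\R^3$ the obstruction is blow-up. The next theorem answers the small data question above in the negative, with no sign or symmetry condition on the data.

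\begin{thm}\label{thm4}
Let $d=3$.
\begin{enumerate}
\item[(i)] $T^*(u_0)<\infty$ for every nonzero $u_0\in L^1\cap L^2$.
\item[(ii)] For every nonzero $\phi\in\cS(\R^3)$ there are $c,C,\eps_0>0$ such that
\[
\exp(c\eps^{-2})\le T^*(\eps\phi)\le\exp(C\eps^{-2}),\qquad0<\eps\le\eps_0.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm5}
Let $d=3$ and $s\le-1/2$, or let $d=2$ and $s<-1/2$. The data for which \eqref{NLS} has a weak solution on some interval $[0,T)$ form a meagre subset of $H^{s,\sigma}(\R^d)$ for every $\sigma\ge0$. The same holds in the radial subspace $H^s_{\rm rad}(\R^d)$.
\end{thm}

\begin{rem}
Theorems \ref{thm3} and \ref{thm5} give the necessity in Theorems \ref{thm1} and \ref{thm2}. By Theorem \ref{thm4} and scaling, there are radial Schwartz data that are arbitrarily small in $\dot H^{-1/2}(\R^3)$ and have arbitrarily short lifespan. Thus the theorem of \cite{BBC} has no analogue for $|u|^2$. We do not decide whether all radial data in $H^{-1/2}(\R^2)$ have weak solutions, nor whether the range of Theorem \ref{thm2} with $\rho<\sigma$ is correct in $\R^3$.
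\end{rem}

Theorems \ref{thm4} and \ref{thm5} rest on the test function method, which was applied to \eqref{NLS} and its variants in \cite{IW13,II15}. Testing against special solutions of the linear equation is an idea from the critical Strauss problem for wave equations \cite{ZH14,ISW19}. Here it succeeds because the Schr\"odinger evolution of $|x|^{-1}$ in $\R^3$, although it oscillates, has a real part comparable to its modulus.

Section 2 introduces the function spaces and reduces well-posedness to a bilinear estimate. Section 3 contains the convolution estimates, and Section 4 derives the bilinear estimate from them. Theorems \ref{thm3}, \ref{thm4}, and \ref{thm5} are proved in Section 5.

\section{Notation and preliminaries}
Replacing $u$ by $\overline\eta u$, we assume $\eta=1$. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Fix $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The spatial Fourier transform is $\widehat f$, and
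\[
\widetilde u(\mu,\xi)=(\mathcal F_{t,x}u)(\mu+|\xi|^2,\xi).
\]

The letters $L,M,N$ denote numbers in $\{1,2,4,\dots\}$. Let $A_1=[0,2)$ and $A_N=[N,2N)$ for $N\ge2$. The operators $P_N$ and $Q_L$ restrict $\widetilde u$ to $|\xi|\in A_N$ and to $|\mu|\in A_L$. The operator $H_M$ is the orthogonal projection onto the spherical harmonics with degree in $A_M$. It commutes with the Fourier transform \cite[Chapter IV]{SW71}, and hence with $P_N$ and $Q_L$.

We say that $f$ has \emph{degree at most $M$} if its spherical harmonic expansion contains only degrees $\le M$. Equivalently, $f$ agrees with a polynomial of degree $\le M$ on almost every sphere centred at the origin. Conjugation and rotation preserve this property, and degree bounds add under multiplication.

Define
\[
\cN(u,v)(t)=-i\int_0^te^{-i(t-t')\Delta}(u\overline v)(t')\,dt',\qquad
S(I)=L^\infty(I;L^2)\cap L^{8/d}(I;L^4).
\]
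For $0\in I$, the Strichartz estimates give $\|e^{-it\Delta}f\|_{S(I)}\lesssim\|f\|_{L^2}$ and
\begin{equation}\label{Str}
\|\cN(u,v)\|_{S(I)}\lesssim\|u\|_{L^2(I;L^4)}\|v\|_{L^2(I;L^4)}
\le|I|^{1-\frac d4}\|u\|_{S(I)}\|v\|_{S(I)}.
\end{equation}
This yields the $L^2$-solution and its uniqueness in both time directions. For $d=3$ it also gives
\begin{equation}\label{L2}
T^*(u_0)>c\|u_0\|_{L^2}^{-4},\qquad
\|u(t)\|_{L^2}\sim\|u_0\|_{L^2}\quad\text{for }0\le t\le c\|u_0\|_{L^2}^{-4}.
\end{equation}
We also use the local smoothing estimate \cite{CS88}: for compact $K\subset\R^{1+d}$,
\begin{equation}\label{LS}
\|e^{\pm it\Delta}f\|_{L^2(K)}\lesssim_K\|f\|_{H^{-1/2}}.
\end{equation}

\subsection{Function spaces}
The parameter $0<\kappa<1/10$ will be chosen small in terms of the Sobolev indices.

\begin{defn}\label{defZ}
Let $W(\mu,\xi)=\min\bigl(\la\mu\ra^{\frac12+\kappa},\la\xi\ra^{4\kappa}\la\mu\ra^{\frac12-\kappa}\bigr)$. Define
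\[
\|u\|_{X^{s,\sigma}}=\bigl\|\la\xi\ra^sW\la\Omega\ra^\sigma\widetilde u\bigr\|_{L^2_{\mu,\xi}},
\qquad Z^{s,\sigma}=X^{s,\sigma}\cap C_b(\R;H^{s,\sigma}).
\]
The space $Z^{s,\sigma}(I)$ consists of the restrictions to the time interval $I$, with the quotient norm. We abbreviate $X=X^{0,0}$ and $Z=Z^{0,0}$.
\end{defn}

We have $W(\mu+\nu,\xi)\lesssim\la\nu\ra W(\mu,\xi)$ and $W\le\la\mu\ra$. Hence multiplication by a function in $C_c^\infty(\R_t)$ is bounded on $X^{s,\sigma}$ and $Z^{s,\sigma}$, and
\begin{equation}\label{lin}
\|\chi(t)e^{-it\Delta}f\|_{Z^{s,\sigma}}\lesssim\|f\|_{H^{s,\sigma}}.
\end{equation}

\begin{lem}\label{basic}
Let $s>-1/2$, $\sigma\ge0$, and $\alpha=2-d/2+\min(s,0)>0$. Then $X^{s,\sigma}$ embeds continuously in $L^2_{\rm loc}(\R^{1+d})$. For $0<\lambda\le1$,
\begin{equation}\label{scale}
\|u_\lambda(0)\|_{H^{s,\sigma}}\le\lambda^\alpha\|u(0)\|_{H^{s,\sigma}},\qquad
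\|\chi(t)u_\lambda\|_{X^{s,\sigma}}\lesssim\lambda^{\alpha-2\kappa}\|u\|_{Z^{s,\sigma}}.
\end{equation}
\end{lem}

\begin{proof}
Where $\la\mu\ra\le\la\xi\ra^2$ we have $W=\la\mu\ra^{1/2+\kappa}$. This part of $u$ has the form $\int e^{it\mu}e^{-it\Delta}f_\mu\,d\mu$ with $\int\|f_\mu\|_{H^s}d\mu\lesssim\|u\|_{X^{s,0}}$, so \eqref{LS} applies. Elsewhere $\la\xi\ra^sW\ge1$. This proves the embedding.

The first bound in \eqref{scale} follows from $\la\lambda\xi\ra^s\le\lambda^{\min(s,0)}\la\xi\ra^s$. For the second, write $u_\lambda=v+w$ with $\widetilde v=\chi(\mu)\widetilde{u_\lambda}$. Then $e^{it\Delta}v$ is the convolution in time of $e^{it\Delta}u_\lambda$ with a Schwartz function, so
\[
\|\chi v\|_{X^{s,\sigma}}\lesssim\|\chi e^{it\Delta}v\|_{H^1_tH^{s,\sigma}}
\lesssim\|u_\lambda\|_{L^\infty_tH^{s,\sigma}}\le\lambda^\alpha\|u\|_{Z^{s,\sigma}}.
\]
If $|\lambda^2\mu|\ge1$, then $W(\lambda^2\mu,\lambda\xi)\lesssim\lambda^{1-2\kappa}W(\mu,\xi)$. The dilation in time contributes $\lambda^{-1}$ to the $L^2_t$-norm. Therefore $\|w\|_{X^{s,\sigma}}\lesssim\lambda^{\alpha-2\kappa}\|u\|_{X^{s,\sigma}}$.
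\end{proof}

\subsection{The bilinear estimate and proof of well-posedness}

\begin{prop}\label{bil}
Let $d\in\{2,3\}$ and $0\le\rho\le\sigma$. Assume
\begin{gather}
s_1+s_2>-1,\qquad2\sigma-\rho\ge-s_1-s_2-\tfrac12,\label{cond1}\\
s_3<\min(s_1,s_2)+\tfrac12,\qquad s_3<s_1+s_2+2-\tfrac d2.\label{cond2}
\end{gather}
Then, for all sufficiently small $\kappa>0$,
\[
\|\chi(t)\cN(u_1,u_2)\|_{Z^{s_3,\rho}}\lesssim\|u_1\|_{X^{s_1,\sigma}}\|u_2\|_{X^{s_2,\sigma}}.
\]
\end{prop}

The operator is first defined for inputs of bounded spatial frequency and then extended by density. If $s_1,s_2>-1/2$, Lemma \ref{basic} shows that the extension solves $(i\partial_t-\Delta)w=u_1\overline{u_2}$, $w(0)=0$, in distributions for $|t|<1$. By uniqueness for the linear equation in $C_tH^{s_3}$, its restriction to $[0,T]$, $T\le1$, depends only on the restrictions of $u_1,u_2$. For the same reason, \eqref{weak} is equivalent to the integral equation in our solution classes.

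\begin{proof}[Proof of the sufficiency in Theorem \ref{thm1}]
Proposition \ref{bil} applies with $s_1=s_2=s_3=s$ and $\rho=\sigma$. We also require $2\kappa<\alpha$. By \eqref{scale} we may assume that the data lie in a small ball. By \eqref{lin}, the map
\[
u\mapsto\chi e^{-it\Delta}u_0+\chi\cN(u,u)
\]
is then a contraction on a small ball of $Z^{s,\sigma}$. Its fixed point solves \eqref{NLS} on $[0,1]$ and is a Lipschitz function of $u_0$.

Suppose that $u,v\in Z^{s,\sigma}$ solve \eqref{NLS} on $[0,T]$ with the same datum. For small $\lambda$, the functions $U=\chi u_\lambda$ and $V=\chi v_\lambda$ are small in $X^{s,\sigma}$ by \eqref{scale}. If $z$ is any extension of $(U-V)|_{[0,1]}$, then
\[
U-V=\cN(z,U)+\cN(V,z)\quad\text{on }[0,1].
\]
Hence $\|U-V\|_{Z^{s,\sigma}([0,1])}\le\frac12\|U-V\|_{Z^{s,\sigma}([0,1])}$, and $u=v$ on $[0,\lambda^2]$. Repeating this after time translations gives $u=v$ on $[0,T]$.

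Finally, derivatives and rotation fields commute with $\Delta$ and obey the Leibniz rule. The usual persistence of regularity based on \eqref{Str} therefore places the $L^2$-solution with Schwartz datum in $C^1([0,T^*);H^{k,k})$ for all $k$. By uniqueness it agrees with the solution just constructed.
\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{thm2}]
For $s>0$ we use Theorem \ref{thm1}. Let $-1/2<s\le0$. Proposition \ref{bil} applies with $d=2$ when $(s_1,s_2,s_3;\sigma,\rho)$ is any of
\[
(s,s,0;\sigma,\rho),\quad(s,0,0;\rho,\rho),\quad(0,s,0;\rho,\rho),\quad(0,0,0;\rho,\rho).
\]
After rescaling, $v=\chi e^{-it\Delta}u_0$ is small in $X^{s,\sigma}\subset X^{s,\rho}$. Thus $w\mapsto\chi\cN(v+w,v+w)$ is a contraction on a small ball of $Z^{0,\rho}$, and $u=v+w$ is the required solution. Two solutions in the stated class belong to $Z^{s,\rho}([0,T])$, and their difference belongs to $Z^{0,\rho}([0,T])$. The preceding uniqueness argument applies with the difference measured in $Z^{0,\rho}$. It also gives agreement with the $L^2$-solution.
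\end{proof}

\section{Key convolution estimates}
Let $f_1,f_2,f_3\in L^2(\R^d)$ be nonnegative, with $f_j$ supported in $\{|\xi|\in A_{N_j}\}$. We write $N_{\max}$ and $N_{\min}$ for the largest and the smallest $N_j$. For $c\in\R$, put
\[
T_c(f_1,f_2,f_3)=\iint_{|2\xi_2\cdot\xi_3-c|\le2}f_1(\xi_2+\xi_3)f_2(\xi_2)f_3(\xi_3)\,d\xi_2d\xi_3.
\]
All constants in this section are independent of $c$. The first estimate uses no angular regularity. It is of the type proved in \cite[Section 11]{Tao01}, and we include a short proof.

\begin{lem}\label{conv3}
If $d=3$, then $T_c(f_1,f_2,f_3)\lesssim N_{\max}^{-1/2}\prod_j\|f_j\|_{L^2}$.
\end{lem}

\begin{proof}
By symmetry we may assume $N_2\ge N_3$, and then $N_2\sim N_{\max}$ unless $T_c=0$. If $N_2=1$, we use $T_c\le\|f_1\|_{L^2}\|f_2\|_{L^2}\|f_3\|_{L^1}$. Let $N_2\ge2$, and set
\[
E_\xi=\{\zeta:|2\zeta\cdot\xi-c|\le2\},\qquad
h(\xi)=\int_{E_\xi}f_1(\zeta+\xi)f_2(\zeta)\,d\zeta.
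\]
Expand $h(\xi)^2$ as an integral in $(\zeta,\zeta')$. Apply $2ab\le a^2+b^2$ with $a=f_1(\zeta+\xi)f_2(\zeta')$ and $b=f_1(\zeta'+\xi)f_2(\zeta)$, and put $p=\zeta+\xi$. We obtain
\[
\|h\|_{L^2}^2\le\iint f_1(p)^2f_2(\zeta')^2\,
\bigl|\{\xi:p-\xi\in E_\xi,\ \zeta'\in E_\xi\}\bigr|\,dp\,d\zeta'.
\]
The second condition confines $\xi$ to a slab of width $2/|\zeta'|$. The first confines $|\xi-p/2|^2$ to an interval of length $2$, so it defines a set of area at most $2\pi$ in each plane. The measure in the integrand is thus at most $4\pi/N_2$. The Cauchy--Schwarz inequality in $\xi$ completes the proof.
\end{proof}

Angular regularity enters only through the next lemma. We write $|\zeta\wedge\xi|$ for the area of the parallelogram spanned by $\zeta$ and $\xi$.

\begin{lem}\label{trace}
If $f\in L^2(\R^d)$ has degree at most $M$, then
\begin{equation}\label{tr}
\sup_{\xi\in\R^d,\,c\in\R}\ \int_{|2\zeta\cdot\xi-c|\le2}|\zeta\wedge\xi|\,|f(\zeta)|^2\,d\zeta\lesssim M\|f\|_{L^2}^2.
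\end{equation}
\end{lem}

\begin{proof}
After a rotation, $\xi=|\xi|e_1$ and $|\zeta\wedge\xi|\le|\xi|\sum_{j\ge2}|\zeta^{(j)}|$. It suffices to treat $j=2$. Write $(\zeta^{(1)},\zeta^{(2)})=(r\cos\theta,r\sin\theta)$, and fix $r$ and, if $d=3$, also $\zeta^{(3)}$. On this circle $f$ is a trigonometric polynomial of degree at most $M$. Hence
\[
\sup_\theta|f|^2\lesssim M\int_0^{2\pi}|f|^2\,d\theta.
\]
The substitution $y=|\xi|r\cos\theta$ gives
\[
\int_{|2|\xi|r\cos\theta-c|\le2}|\xi|\,r|\sin\theta|\,d\theta\le4.
\]
We multiply these bounds and integrate in the remaining variables.
\end{proof}

\begin{prop}\label{convang}
Let $d\in\{2,3\}$ and $N_3\le2^{-5}N_2$. If $f_1$ or $f_2$ satisfies \eqref{tr}, then
\[
T_c(f_1,f_2,f_3)\lesssim M^{\frac12}N_2^{-1}N_3^{\frac{d-2}2}
\log^{\frac12}\Bigl(2+\frac{N_2N_3}M\Bigr)\prod_j\|f_j\|_{L^2}.
\]
\end{prop}

\begin{proof}
Let $\{j,k\}=\{1,2\}$, where $f_j$ satisfies \eqref{tr}. Put $\xi_1=\xi_2+\xi_3$ and
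\begin{gather*}
D=\{(\xi_2,\xi_3):|2\xi_2\cdot\xi_3-c|\le2,\ |\xi_2|\in A_{N_2},\ |\xi_3|\le2N_3\},\\
w=M+|\xi_2\wedge\xi_3|=M+|\xi_1\wedge\xi_3|.
\end{gather*}
By the Cauchy--Schwarz inequality,
\[
T_c^2\le\iint_Dw\,f_j(\xi_j)^2f_3(\xi_3)^2\cdot\iint_Dw^{-1}f_k(\xi_k)^2.
\]
For fixed $\xi_3$, the first condition in $D$ has the form $|2\xi_j\cdot\xi_3-c'|\le2$. So \eqref{tr} bounds the first factor by $CM\|f_j\|_{L^2}^2\|f_3\|_{L^2}^2$.

In the second factor, fix $\xi_k$ and write $\xi_3=a\xi_k/|\xi_k|+y$ with $y\perp\xi_k$. Then $w\sim M+N_2|y|$. The product $\xi_2\cdot\xi_3$ equals $a|\xi_2|$ if $k=2$, and $a|\xi_1|-a^2-|y|^2$ if $k=1$. In both cases its $a$-derivative is comparable to $N_2$ for $|a|\le2N_3$. For fixed $y$, therefore, $a$ lies in an interval of length $O(N_2^{-1})$. It remains to note that
\[
\frac1{N_2}\int_{y\in\R^{d-1},\,|y|\le2N_3}\frac{dy}{M+N_2|y|}
\lesssim\frac{N_3^{d-2}}{N_2^2}\log\Bigl(2+\frac{N_2N_3}M\Bigr).\qedhere
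\]
\end{proof}

\section{Proof of the bilinear estimate}
Throughout this section,
\[
B=N_{\min}^{\frac{d-3}2}N_{\max}^{-\frac12}.
\]
The estimates below involve a factor $\vartheta$. They always hold with $\vartheta=1$. If $N_3\le2^{-5}N_2$ and one of the two inputs has degree at most $M$, they hold with
\[
\vartheta=\min(1,MN_3/N_2).
\]

\begin{prop}\label{block}
For $j=1,2$, let $v_j=Q_{L_j}P_{N_j}v_j$ and $\|v_j\|_{L^2_{t,x}}=1$. Put $F=Q_{L_3}P_{N_3}(v_1\overline{v_2})$. Then
\begin{align}
\|F\|_{L^2}&\lesssim L_{\min}^{\frac12}N_{\min}^{\frac d2},\label{b1}\\
\|F\|_{L^2}&\lesssim(L_1L_2L_3)^{\frac12}B.\label{b2}
\end{align}
If $N_3\le2^{-5}N_2$, we also have
\begin{align}
\|F\|_{L^2}&\lesssim(L_1L_2L_3)^{\frac12}BN_3^{2\kappa}\vartheta^{\frac12-\kappa},\label{b3}\\
\|\widetilde F\|_{L^2_\xi L^1_\mu}&\lesssim(L_1L_2L_3)^{\frac12}BN_3.\label{b4}
\end{align}
\end{prop}

\begin{proof}
We pair $F$ with $v_3=Q_{L_3}P_{N_3}v_3$ of norm one. This leads to the integral of $\prod_j|\widetilde v_j(\mu_j,\xi_j)|$ in $(\mu_2,\mu_3,\xi_2,\xi_3)$, where
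\begin{equation}\label{res}
\xi_1=\xi_2+\xi_3,\qquad\mu_2+\mu_3-\mu_1=2\xi_2\cdot\xi_3.
\end{equation}
Young's inequality, first in $\mu$ and then in $\xi$, gives \eqref{b1}. For $d=2$, the bound \eqref{b2} is the estimate
\[
\Bigl|\iint v_1\overline{v_2}\,\overline{v_3}\,dxdt\Bigr|
\lesssim(L_1L_2L_3)^{\frac12}(N_{\min}N_{\max})^{-\frac12}\prod_j\|v_j\|_{L^2}
\]
of \cite[Proposition 4.3]{HKO}.

For integers $k$, put $f_{j,k}(\xi)=\|\widetilde v_j(\cdot,\xi)\|_{L^2(k,k+1)}$. By \eqref{res} and Young's inequality on unit intervals, the integral is at most
\[
\sum_{k_1,k_2,k_3}T_{k_2+k_3-k_1}(f_{1,k_1},f_{2,k_2},f_{3,k_3}).
\]
Since $\sum_k\|f_{j,k}\|_{L^2}\lesssim L_j^{1/2}$, Lemma \ref{conv3} gives \eqref{b2} for $d=3$.

For $\vartheta=1$, \eqref{b3} follows from \eqref{b2}. Let $\vartheta<1$, and let $v_j$ have degree at most $M$. Applying Lemma \ref{trace} to $\widetilde v_j(\mu,\cdot)$ and integrating in $\mu$, we see that each $f_{j,k}$ satisfies \eqref{tr}. The constant in Proposition \ref{convang} is comparable to
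\[
B\vartheta^{\frac12}\log^{\frac12}(2+N_3^2/\vartheta)\lesssim BN_3^{2\kappa}\vartheta^{\frac12-\kappa},
\]
which proves \eqref{b3}.

For \eqref{b4}, take $f\ge0$ with $\|f\|_{L^2}=1$, supported in $|\xi|\le2N_3$. For fixed $\mu_1,\mu_2,\xi_2$, the set of such $\xi_3$ with $|\mu_3|\le2L_3$ in \eqref{res} has measure $O(L_3N_3^{d-1}/N_2)=O(L_3B^2N_3^2)$. The Cauchy--Schwarz inequality gives
\begin{multline*}
\iint_{|\mu_3|\le2L_3}|\widetilde v_1(\mu_1,\xi_2+\xi_3)|\,f(\xi_3)\,|\widetilde v_2(\mu_2,\xi_2)|\,d\xi_2d\xi_3\\
\lesssim L_3^{\frac12}BN_3\|\widetilde v_1(\mu_1,\cdot)\|_{L^2}\|\widetilde v_2(\mu_2,\cdot)\|_{L^2}.
\end{multline*}
Integration in $\mu_1,\mu_2$ and duality complete the proof.
\end{proof}

Next we sum over the modulations. Define
\[
\cJ F(t)=\int_{-\infty}^te^{-(t-t')}e^{-i(t-t')\Delta}F(t')\,dt',
\qquad\text{so that}\quad\widetilde{\cJ F}=\frac{\widetilde F}{1+i\mu}.
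\]

\begin{prop}\label{dyadic}
If $u_j=P_{N_j}u_j$ for $j=1,2$, then
\[
\|\cJ P_{N_3}(u_1\overline{u_2})\|_Z\lesssim N_3^{6\kappa}B\vartheta^{\frac12-2\kappa}\|u_1\|_X\|u_2\|_X.
\]
\end{prop}

\begin{proof}
Let $\|u_j\|_X=1$, $v_j=Q_{L_j}u_j$, and $F=Q_{L_3}P_{N_3}(v_1\overline{v_2})$. Each $\cJ F$ is continuous in time with values in $L^2$, and
\begin{equation}\label{sup}
\|\cJ F\|_{L^\infty_tL^2_x}\lesssim L_3^{-1}\|\widetilde F\|_{L^2_\xi L^1_\mu}\lesssim L_3^{-\frac12}\|F\|_{L^2}.
\end{equation}
In all cases, therefore,
\begin{equation}\label{crude}
\|v_j\|_{L^2}\lesssim L_j^{-\frac12+\kappa},\qquad
\|\cJ F\|_Z\lesssim L_3^{-\frac12+\kappa}\|F\|_{L^2}.
\end{equation}
We estimate the sum of $\|\cJ F\|_Z$ over $L_1,L_2,L_3$.

\emph{Case 1: $L_{\max}\ge2^6N_{\max}^2$.} By \eqref{res}, the two largest $L_j$ are comparable. By \eqref{b1} and \eqref{crude}, these terms contribute at most a constant times
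\[
N_{\min}^{\frac d2}N_{\max}^{-2+6\kappa}
=N_{\min}^{6\kappa}B\,(N_{\min}/N_{\max})^{\frac32-6\kappa}.
\]
This is acceptable because $\vartheta\gtrsim N_{\min}/N_{\max}$.

\emph{Case 2: $L_{\max}<2^6N_{\max}^2$ and $N_3>2^{-5}N_2$.} Here $N_3\sim N_{\max}$. By \eqref{b2} and \eqref{crude}, the contribution is $\lesssim B\sum(L_1L_2L_3)^\kappa\lesssim BN_3^{6\kappa}$.

\emph{Case 3: $L_{\max}<2^6N_{\max}^2$ and $N_3\le2^{-5}N_2$.} Now $N_1\sim N_2\sim N_{\max}$, so $\|v_j\|_{L^2}\lesssim L_j^{-1/2-\kappa}$. From \eqref{b3},
\[
\|\cJ F\|_X\lesssim N_3^{4\kappa}L_3^{-\frac12-\kappa}\|F\|_{L^2}
\lesssim(L_1L_2L_3)^{-\kappa}N_3^{6\kappa}B\vartheta^{\frac12-\kappa}.
\]
From \eqref{sup}, \eqref{b3}, \eqref{b4}, and $\min(a,b)\le a^{1-2\kappa}b^{2\kappa}$,
\begin{align*}
\|\cJ F\|_{L^\infty_tL^2_x}
&\lesssim(L_1L_2)^{-\kappa}B\min\bigl(N_3^{2\kappa}\vartheta^{\frac12-\kappa},N_3L_3^{-\frac12}\bigr)\\
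&\le(L_1L_2L_3)^{-\kappa}N_3^{4\kappa}B\vartheta^{\frac12-2\kappa}.
\end{align*}
Both bounds are summable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bil}]
With $G=\cJ(e^{-t}\chi(t/2)u_1\overline{u_2})$, we have
\[
\chi(t)\cN(u_1,u_2)=-i\chi(t)\bigl(e^tG(t)-e^{-it\Delta}G(0)\bigr).
\]
By \eqref{lin} and the boundedness of time cutoffs, it suffices to estimate $\cJ(u_1\overline{u_2})$ in $Z^{s_3,\rho}$.

Put $a=\max(0,-s_1-s_2-\frac12)$. By \eqref{cond1}, $a\le2\sigma-\rho$, and $a<\frac12-2\kappa$ for small $\kappa$. We claim that for $u_j=P_{N_j}u_j$ with $\|u_j\|_{X^{0,\sigma}}=1$,
\begin{equation}\label{claim}
\|\cJ P_{N_3}(u_1\overline{u_2})\|_{Z^{0,\rho}}\lesssim N_3^{6\kappa}B\,(N_3/N_{\max})^a.
\end{equation}
The function on the left is $\sum_MG_M$, where
\[
G_M=\cJ P_{N_3}\bigl(H_Mu_1\overline{H_{\le M}u_2}+H_{<M}u_1\overline{H_Mu_2}\bigr)
\]
has degree at most $4M$. Thus $H_{M'}G_M=0$ for $M'>4M$, and Young's inequality for sequences gives
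\begin{equation}\label{para}
\Bigl\|\sum_MG_M\Bigr\|_{Z^{0,\rho}}\lesssim\Bigl(\sum_MM^{2\rho}\|G_M\|_Z^2\Bigr)^{\frac12}\qquad\text{if }\rho>0.
\end{equation}
Let $c_M=\|H_Mu_1\|_{X^{0,\sigma}}+\|H_Mu_2\|_{X^{0,\sigma}}$, so that $\sum c_M^2\lesssim1$.

Suppose first that $a=0$ or $N_3>2^{-5}N_2$. Then the last factor in \eqref{claim} is comparable to $1$, and we use Proposition \ref{dyadic} with $\vartheta=1$. If $\rho=0$, it gives \eqref{claim} directly. If $\rho>0$, it gives $M^\rho\|G_M\|_Z\lesssim N_3^{6\kappa}Bc_M$, and \eqref{para} applies.

Now let $a>0$ and $N_3\le2^{-5}N_2$. We decompose the factor of lower degree into pieces $H_{M'}$ and use $2\sigma-\rho\ge a$. Proposition \ref{dyadic} gives
\begin{gather*}
M^\rho\|G_M\|_Z\lesssim N_3^{6\kappa}B\,c_M\sum_{M'\le M}(M'/M)^{\sigma-\rho}\,b_{M'},\\
b_{M'}=(M')^{-a}\min(1,M'N_3/N_2)^{\frac12-2\kappa}.
\end{gather*}
Since $0<a<\frac12-2\kappa$, we have $\sum b_{M'}\lesssim(N_3/N_2)^a$. If $\rho>0$, \eqref{claim} follows from \eqref{para}. If $\rho=0$, then $\sigma\ge a/2>0$, and we can sum in $M$ by the triangle inequality. This proves \eqref{claim}.

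It remains to sum over the frequencies, with the coefficient
\[
\Gamma=N_1^{-s_1}N_2^{-s_2}N_3^{s_3+6\kappa}B\,(N_3/N_{\max})^a.
\]
If $N_3>2^{-5}N_2$, then $N_3\sim\max(N_1,N_2)\sim N_{\max}$, and $\Gamma\lesssim N_{\max}^{-\delta}$ for some $\delta>0$ when $\kappa$ is small. Indeed, it suffices to check this at $N_{\min}=1$ and at $N_{\min}\sim N_{\max}$, where it amounts to the two conditions \eqref{cond2}. These terms are absolutely summable.

If $N_3\le2^{-5}N_2$, the exponent of $N_1\sim N_2$ in $\Gamma$ is $-s_1-s_2-\frac12-a\le0$. Hence
\[
\Gamma\lesssim N_3^{s_3-s_1-s_2-2+\frac d2+6\kappa}\le N_3^{-\delta}.
\]
We sum in $N_3$, and then over $N_1\sim N_2$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Optimality and blow-up}

\subsection{Discontinuity of the flow}
The data below are smooth versions of those in \cite[Section 5]{HKO}. The additional observation is that their free evolutions are small in $L^4$. This controls the higher iterates without any well-posedness theory below $L^2$.

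\begin{lem}\label{second}
Let $N$ be large and $\delta$ small. Let $f\in\cS(\R^d)$ satisfy $\sup_t\|e^{-it\Delta}f\|_{L^4}\lesssim\delta$, and let $\widehat f\ge0$ be supported in $\{||\xi|^2-N^2|\le4\}$. Put
\[
\Gamma_f(\xi)=\int\widehat f(\zeta+\xi)\widehat f(\zeta)\,d\zeta.
\]
Then $T^*(f)>1$. For $0<t\le1/12$ and $E\subset\{|\xi|<2\}$, the $L^2$-solution satisfies
\[
\|P_1u(t)\|_{L^2}\lesssim\delta^2,\qquad
\|\widehat u(t)\|_{L^2(E)}\ge ct\|\Gamma_f\|_{L^2(E)}-C\delta^3.
\]
\end{lem}

\begin{proof}
Let $v=e^{-it\Delta}f$, so that $P_1v=0$. By \eqref{Str}, the equation $w=\cN(v+w,v+w)$ has a solution with
\[
\|w\|_{S([0,1])}\lesssim\delta^2,\qquad\|w-\cN(v,v)\|_{S([0,1])}\lesssim\delta^3,
\]
and $u=v+w$. The modulus of the Fourier transform of $\cN(v,v)(t)$ is a constant times
\[
\Bigl|\int_0^t\!\int e^{2it'\xi\cdot\zeta}\widehat f(\zeta+\xi)\widehat f(\zeta)\,d\zeta dt'\Bigr|.
\]
If $|\xi|<2$, then $|2\xi\cdot\zeta|=||\zeta+\xi|^2-|\zeta|^2-|\xi|^2|\le12$ on the support of the integrand. So the exponential has real part at least $1/2$.
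\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) Let $\psi\in C_c^\infty(\R^d)$ be positive in the open unit ball and zero outside it. Write $\xi=(\xi^{(1)},\xi')$, and set
\[
\widehat f(\xi)=\delta N^{\frac34}\psi\bigl(N(\xi^{(1)}-N),\xi'\bigr).
\]
By the Hausdorff--Young inequality, $\|e^{-it\Delta}f\|_{L^4}\lesssim\|\widehat f\|_{L^{4/3}}\sim\delta$. Each rotation field applied to $\widehat f$ costs a factor $O(N)$. By interpolation,
\[
\|f\|_{H^{s,\sigma}}\lesssim\delta N^{s+\sigma+\frac14}.
\]
On $E=\{|\xi^{(1)}|\le N^{-1},\ \frac12\le|\xi'|\le1\}$ we have $\Gamma_f\gtrsim\delta^2N^{1/2}$. If $\delta/t$ is small, Lemma \ref{second} gives $\|\widehat u(t)\|_{L^2(E)}\gtrsim t\delta^2$.

Apply Lemma \ref{trace}, with $\xi=Ne_1$ and $c=0$, to the Fourier transform of $H_{\le M}P_1u(t)$. Estimating $H_{>M}P_1u(t)$ in $L^2$, we find
\[
t\delta^2\lesssim(M/N)^{\frac12}\delta^2+M^{-\rho}\|u(t)\|_{H^{s,\rho}}.
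\]
Taking $M$ to be a small multiple of $t^2N$ gives $\|u(t)\|_{H^{s,\rho}}\gtrsim_t\delta^2N^\rho$. Now choose $\delta=\delta_0N^{-\rho/2}$ with $\delta_0/t$ small. The lower bound is independent of $N$, whereas $\|f\|_{H^{s,\sigma}}\lesssim N^{s+\sigma+1/4-\rho/2}\to0$.

(ii) Let $\gamma=\delta(\log N)^{-1/4}$ and
\[
\widehat f(\xi)=\gamma N^{\frac12}\chi\bigl((|\xi|^2-N^2)/2\bigr).
\]
Then $\|\widehat f\|_{L^1}\sim\|f\|_{L^2}\sim\gamma N^{1/2}$. The Bessel function bound $|J_0(y)|\lesssim\la y\ra^{-1/2}$ gives $|e^{-it\Delta}f(x)|\lesssim\gamma N^{1/2}\la Nx\ra^{-1/2}$. Splitting at $|x|=N$, we obtain
\[
\|e^{-it\Delta}f\|_{L^4}^4\lesssim\gamma^4\log N+\gamma^2N^{-1}\|f\|_{L^2}^2\lesssim\delta^4.
\]
Let $\xi\in E=\{N^{-1}\le|\xi|\le\frac12\}$. The set of $\zeta$ with $||\zeta|^2-N^2|\le1$ and $|\xi\cdot\zeta|\le\frac14$ has measure $\gtrsim(N|\xi|)^{-1}$. On it, $\widehat f(\zeta)=\widehat f(\zeta+\xi)=\gamma N^{1/2}$. Thus $\Gamma_f(\xi)\gtrsim\gamma^2/|\xi|$ and $\|\Gamma_f\|_{L^2(E)}\gtrsim\delta^2$. Fix $\delta$ with $\delta/t$ small. Then $\|u(t)\|_{H^s}\gtrsim t\delta^2$ by Lemma \ref{second}, while $\|f\|_{H^{s,\sigma}}\lesssim\gamma\to0$ as $N\to\infty$.
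\end{proof}

\subsection{A test function in three dimensions}
Let $d=3$. Put $r=r(t,x)=(1+t^2+|x|^4)^{1/4}$ and $\erf z=\frac2{\sqrt\pi}\int_0^ze^{-y^2}dy$. With the principal square root, define
\begin{equation}\label{Phi}
\Phi(t,x)=\frac1{|x|}\erf\Bigl(\frac{|x|}{2\sqrt{1+it}}\Bigr)
=\frac1{\sqrt{\pi(1+it)}}\int_0^1e^{-\frac{y^2|x|^2}{4(1+it)}}\,dy.
\end{equation}

\begin{lem}\label{Philem}
The function $\Phi$ is smooth, and
\[
\cP\Phi=0,\qquad\Re\Phi\sim|\Phi|\sim r^{-1},\qquad|\nabla\Phi|\lesssim r^{-1}\la t\ra^{-\frac12}.
\]
\end{lem}

\begin{proof}
The second formula in \eqref{Phi} shows smoothness. The function $\erf(y/(2\sqrt w))$ is annihilated by $\partial_w-\partial_y^2$, and $\Delta=|x|^{-1}\partial_{|x|}^2|x|$ on radial functions. Hence $\cP\Phi=0$.

The number $z=|x|/(2\sqrt{1+it})$ satisfies $|\arg z|\le\pi/4$. Therefore $|e^{-z^2}|\le1$ and $\Re z\ge|z|/\sqrt2$, so that
\begin{align*}
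|1-\erf z|&=\frac2{\sqrt\pi}\Bigl|\int_0^\infty e^{-(z+y)^2}dy\Bigr|\\
&\le\frac2{\sqrt\pi}\int_0^\infty e^{-y^2-\sqrt2|z|y}\,dy\le1-c\min(1,|z|).
\end{align*}
Also $|\erf z|\le2|z|$. It follows that $\Re\erf z\sim|\erf z|\sim\min(1,|z|)$. This is the second assertion, because $r\sim\max(|x|,\la t\ra^{1/2})$.

Differentiating the first formula in \eqref{Phi} gives $|\nabla\Phi|\lesssim|x|^{-2}+|x|^{-1}\la t\ra^{-1/2}$. Differentiating the second gives $|\nabla\Phi|\lesssim|x|\la t\ra^{-3/2}$. We use the former for $|x|\ge\la t\ra^{1/2}$ and the latter otherwise.
\end{proof}

For $\Lambda\ge1$, let $g=g_\Lambda=\chi(\Lambda^{-1}\log r)^4$. It is supported in $r\le e^{2\Lambda}$. All space-time integrals below are over $t\ge0$.

\begin{lem}\label{test}
Let $u$ be a weak solution on $[0,T)$ with $T>e^{4\Lambda}$. Put
\[
Y=\iint\frac{g|u|^2}r\,dxdt,\qquad Y'=\iint_{r\ge e^\Lambda}\frac{g|u|^2}r\,dxdt\le Y.
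\]
There are absolute constants $c,C>0$ such that
\begin{equation}\label{t1}
cY\le\Im\la u_0,(g\Phi)(0)\ra+C\sqrt{Y'}.
\end{equation}
Moreover, for $\psi\in\cS(\R^3)$,
\begin{equation}\label{t2}
|\la u_0,g(0)\psi\ra|\le\iint g|u|^2|e^{it\Delta}\psi|\,dxdt+C_\psi\sqrt{Y/\Lambda}.
\end{equation}
\end{lem}

\begin{proof}
The derivatives of $g$ are supported in $D=\{e^\Lambda\le r\le e^{2\Lambda}\}$, and
\[
|\nabla g|\lesssim\Lambda^{-1}r^{-1}g^{\frac12},\qquad|\cP g|\lesssim\Lambda^{-1}r^{-2}g^{\frac12}.
\]
If $\Theta$ is smooth and $\cP\Theta=0$, then $\cP(g\Theta)=\Theta\,\cP g+2\nabla g\cdot\nabla\Theta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{err}
\iint|u||\cP(g\Theta)|\lesssim\frac{\sqrt{Y'}}\Lambda
\Bigl(\iint_D\frac{|\Theta|^2}{r^3}+\frac{|\nabla\Theta|^2}r\Bigr)^{\frac12}.
\end{equation}
The set $D$ is covered by $O(\Lambda)$ shells $\{r\sim R\}$ with $1\le R\le e^{2\Lambda}$. On such a shell, $|x|\lesssim R$ and $t\lesssim R^2$.

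For $\Theta=\Phi$, Lemma \ref{Philem} bounds the contribution of one shell to the last integral by
\[
C+C\int_0^{CR^2}\frac{dt}{\la t\ra}\lesssim\Lambda.
\]
So the right side of \eqref{err} is $O(\sqrt{Y'})$. The real part of \eqref{weak} with $\Psi=g\Phi$ now gives \eqref{t1}.

For $\Theta=e^{it\Delta}\psi$, unitarity and the dispersive estimate give
\[
\int_{|x|\lesssim R}\bigl(|\Theta|^2+|\nabla\Theta|^2\bigr)dx\lesssim_\psi\min(1,R^3t^{-3}).
\]
The time integral of the right side is $O(R)$, so each shell contributes $O_\psi(1)$. Then \eqref{weak} with $\Psi=g\Theta$ gives \eqref{t2}.
\end{proof}

\subsection{Blow-up and lifespan}

\begin{proof}[Proof of Theorem \ref{thm4} (i)]
Suppose $T^*(u_0)=\infty$. Since $|g\Phi|\lesssim1$ and $Y'\le Y$, \eqref{t1} gives $Y\lesssim1+\|u_0\|_{L^1}$ for all $\Lambda$. Hence $|u|^2/r$ is integrable on $[0,\infty)\times\R^3$, and $Y'\to0$ as $\Lambda\to\infty$. Using \eqref{t1} again, we get
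\[
\iint\frac{|u|^2}r\,dxdt\le C\|u_0\|_{L^1}
\]
with an absolute constant. We apply this to the global solution $u_\lambda$. After a change of variables both sides carry the factor $\lambda^{-1}$, and we obtain
\[
\iint\frac{|u(t,x)|^2}{r(\lambda^{-2}t,\lambda^{-1}x)}\,dxdt\le C\|u_0\|_{L^1}.
\]
Letting $\lambda\to\infty$ gives, by monotone convergence,
\begin{equation}\label{mass}
\int_0^\infty\|u(t)\|_{L^2}^2\,dt\le C\|u_0\|_{L^1}.
\end{equation}

By backward uniqueness, $u(t_0)\ne0$ for every $t_0\ge0$. Applying \eqref{L2} from time $t_0$, we see that the left side of \eqref{mass} is $\gtrsim\|u(t_0)\|_{L^2}^{-2}$. Thus $\|u(t_0)\|_{L^2}^2\gtrsim\|u_0\|_{L^1}^{-1}$ for every $t_0$. This contradicts \eqref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} (ii)]
Here constants may depend on $\phi$, and $\eps$ is small.

\emph{Upper bound.} Suppose $T^*(\eps\phi)>e^{4\Lambda}$, where $\Lambda$ is so large that $\int g(0)|\phi|^2\ge\frac12\|\phi\|_{L^2}^2$. By \eqref{t1}, $Y\lesssim1$. We use \eqref{t2} with $\psi=\overline\phi$. The explicit formula for the propagator gives the standard bound
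\[
|e^{it\Delta}\psi(x)|\lesssim(1+t+|x|)^{-\frac32}.
\]
For $t\le\eps^{-3}$ we have $\|u(t)\|_{L^2}\lesssim\eps$ by \eqref{L2}. These times contribute $O(\eps^2)$ to the integral in \eqref{t2}. For $t\ge\eps^{-3}$ we have $|e^{it\Delta}\psi|\lesssim\eps^{3/2}r^{-1}$, so these times contribute $O(\eps^{3/2}Y)$. Therefore
\[
\eps\lesssim\eps^{\frac32}+\Lambda^{-\frac12}.
\]
This forces $\Lambda\lesssim\eps^{-2}$, which is the upper bound.

\emph{Lower bound.} Write $u=v+w$ with $v=\eps e^{-it\Delta}\phi$, and put
\[
\beta(t)=\sup_{0\le t'\le t}\la t'\ra^{\frac12}\|w(t')\|_{L^{3,\infty}}.
\]
Since $u\in C([0,T^*);H^1)$, the function $\beta$ is continuous, and $\beta(0)=0$. Real interpolation of the dispersive estimate gives
\begin{equation}\label{disp}
\|e^{-it\Delta}f\|_{L^{p,\infty}}\lesssim|t|^{-\frac32+\frac3p}\|f\|_{L^{p',\infty}},\qquad2<p<\infty.
\end{equation}
Fix $t<T^*$. Taking $p=3$, we get
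\[
\|\cN(w,w)(t)\|_{L^{3,\infty}}\lesssim\beta(t)^2\int_0^t\frac{dt'}{(t-t')^{1/2}\la t'\ra}
\lesssim\la t\ra^{-\frac12}\log(2+t)\,\beta(t)^2.
\]

The rest of $w(t)$ is $-i\int_0^tI(t')\,dt'$, where $I(t')=e^{-i(t-t')\Delta}(|u|^2-|w|^2)(t')$. We show that it has no logarithmic loss. Let $A=\eps(\eps+\beta(t))$. We have $||u|^2-|w|^2|\le|v|(|v|+2|w|)$ and $\|v(t')\|_{L^q}\lesssim\eps\la t'\ra^{-3/2+3/q}$ for $q\ge2$. H\"older's inequality with $\frac1q=\frac23-\frac1p$ and \eqref{disp} yield
\[
\|I(t')\|_{L^{p,\infty}}\lesssim A\,(t-t')^{-\frac32+\frac3p}\la t'\ra^{-\frac3p},\qquad p\in\{\tfrac{12}5,3,4\}.
\]
The case $p=3$ gives the bound $CA\la t\ra^{-1/2}$ for the whole integral if $t\le2$, and for the integral over $[t/2,t]$ if $t\ge2$.

For $G=\int_0^{t/2}I(t')\,dt'$, $t\ge2$, we use a real interpolation argument in the spirit of Yamazaki \cite{Ya00}. Given $\lambda>0$, split $G=G_1+G_2$ according to $t'\le\lambda t$ and $t'>\lambda t$. Then
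\[
\|G_1\|_{L^{4,\infty}}\lesssim At^{-\frac12}\lambda^{\frac14},\qquad
\|G_2\|_{L^{12/5,\infty}}\lesssim At^{-\frac12}\lambda^{-\frac14}.
\]
Consequently,
\[
\bigl|\{|G|>\lambda At^{-\frac12}\}\bigr|\lesssim(\lambda^{-\frac34})^4+(\lambda^{-\frac54})^{\frac{12}5}=2\lambda^{-3},
\]
that is, $\|G\|_{L^{3,\infty}}\lesssim At^{-1/2}$. We have proved
\[
\beta(t)\lesssim\eps^2+\eps\beta(t)+\log(2+t)\,\beta(t)^2.
\]
By continuity, $\beta(t)\lesssim\eps^2$ for $t<\min(T^*,\exp(c\eps^{-2}))$ if $c$ is small.

Suppose $T^*<\exp(c\eps^{-2})$. Then $u(t)$ is bounded in $L^{3,\infty}\subset L^2+L^\infty$ on $[0,T^*)$. Split the factor $\overline u$ in $|u|^2$ accordingly, and estimate the two products in $L^{8/5}_tL^{4/3}_x$ and $L^1_tL^2_x$. On every compact interval $J\subset[0,T^*)$, the Strichartz estimates give
\[
\|u\|_{S(J)}\lesssim\|u(\min J)\|_{L^2}+(|J|^{\frac14}+|J|)\|u\|_{S(J)}.
\]
Iteration over finitely many short intervals bounds $\|u(t)\|_{L^2}$ on $[0,T^*)$. By \eqref{L2} the solution extends past $T^*$, a contradiction.
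\end{proof}

\subsection{Nonexistence of local solutions}

\begin{proof}[Proof of Theorem \ref{thm5}]
Let $\mathcal H$ be $H^{s,\sigma}$ or $H^s_{\rm rad}$. We will find radial $\psi_n\in C_c^\infty(\R^d)$ such that
\begin{enumerate}
\item[(a)] $\sup_n\|\psi_n\|_{L^1}<\infty$ and $\|\psi_n\|_{H^{-s}}\to\infty$;
\item[(b)] $\inf_n\Im\la u_0,\psi_n\ra>-\infty$ whenever $u_0$ has a weak solution $u$ on some $[0,T)$.
\end{enumerate}
These properties imply the theorem. By (b), the data in question lie in the union of the closed sets
\[
E_m=\{u_0\in\mathcal H:\Im\la u_0,\psi_n\ra\ge-m\text{ for all }n\},\qquad m=1,2,\dots.
\]
If some $E_m$ had an interior point, it would contain a ball of radius $\delta>0$ about a Schwartz function $f$. As $\psi_n$ is radial, the functional $\Im\la\cdot,\psi_n\ra$ has norm $\|\psi_n\|_{H^{-s}}$ on $\mathcal H$. We would get $\delta\|\psi_n\|_{H^{-s}}\le m+\|f\|_{L^\infty}\|\psi_n\|_{L^1}$, contrary to (a).

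Let $d=3$ and $s\le-1/2$. Put $\lambda=e^{-3n}$ and
\[
\psi_n(x)=\lambda^{-1}(g_n\Phi)(0,x/\lambda).
\]
Lemma \ref{Philem} gives $\|\psi_n\|_{L^1}\lesssim\lambda^2e^{4n}\le1$. With the Sobolev inequality, it also gives $\|\psi_n\|_{H^{-s}}\gtrsim\|\psi_n\|_{L^3}\gtrsim n^{1/3}$. This is (a). The weak solution $u_\lambda$ exists up to time $Te^{6n}$, which exceeds $e^{4n}$ for large $n$. Applying \eqref{t1} to $u_\lambda$ with $\Lambda=n$, we get
\[
\Im\la u_0,\psi_n\ra\ge cY-C\sqrt Y\ge-C^2/(4c),
\]
which proves (b).

Let $d=2$ and $s<-1/2$. Fix a radial $\omega\in C_c^\infty(\R^2)$ with $\widehat\omega\ge0$ and $\widehat\omega(0)>0$. Put
\[
\widehat{h_n}=n^{-1}\mathbf 1_{\{n\le|\xi|\le n+1\}},\qquad\psi_n=\omega h_n.
\]
Then $\|e^{it\Delta}h_n\|_{L^\infty_{t,x}}\lesssim1$ and $\|h_n\|_{H^{1/2}}\sim1$. Consider $\Psi_n=\chi(4t/T)\,\omega\,e^{it\Delta}h_n$. These functions are uniformly bounded and supported in a fixed compact set, and $\|\cP\Psi_n\|_{L^2}\lesssim_T1$ by \eqref{LS}. Hence \eqref{weak} shows that $\la u_0,\psi_n\ra$ is bounded, which gives (b). Finally, $\|\psi_n\|_{L^1}\lesssim1$, $\|h_n\|_{H^s}\sim n^{s-1/2}$, and
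\[
\la\psi_n,\overline{h_n}\ra=c\iint\widehat\omega(\xi-\zeta)\widehat{h_n}(\xi)\widehat{h_n}(\zeta)\,d\xi d\zeta\gtrsim n^{-1}.
\]
Thus $\|\psi_n\|_{H^{-s}}\gtrsim n^{-s-1/2}\to\infty$, and (a) holds.
\end{proof}

\end{document}
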